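\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=0.9in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theo}{Theorem}
\numberwithin{equation}{section}
\def\Z{\mathbb{Z}}\def\R{\mathbb{R}}\def\A{\mathbb{A}}\def\C{\mathbb{C}}
\def\s{\mathbf{s}}\def\T{\mathcal{T}}\def\cS{\mathcal{S}}\def\cO{\mathcal{O}}
\def\wG{\widetilde{G}}\def\el{\mathrm{ell}}\def\disc{\mathrm{disc}}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\End}{End}

\begin{document}
\title[The Shimura correspondence for symplectic coverings]{The local and global Shimura correspondence for coverings of even degree of the symplectic group}
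\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $m$ be any even integer and let $\Sp_{2n}^{(m)}$ be Matsumoto's covering, over a field containing $\mu_{2m}$. We prove the local Langlands correspondence for $\Sp_{2n}^{(m)}$, for all irreducible genuine representations and in every residual characteristic, together with the endoscopic character identities. Over a number field we lift the genuine discrete spectrum to $\GL_{2n}$ and compute the part attached to each discrete Arthur parameter. For generic discrete parameters this gives an explicit multiplicity formula, multiplicity one, and compatibility with the local correspondence at all places.
\end{abstract}
\maketitle

\section*{Introduction}

The genuine representations of a covering group are expected to be classified by means of a dual group \cite{We,GG}. For the $m$-fold covering $\Sp_{2n}^{(m)}$ with $m$ even this group is $\Sp_{2n}(\C)$. When $m=2$ the theta correspondence is available, and it led to the local classification of Gan and Savin \cite{GS} and to the multiplicity formula of Gan and Ichino \cite{GI}. Kaplan \cite{Kap} constructed local factors for general $m$, in part conditionally, with a classification and a Shimura lift as the intended applications. He obtained the lift for $m=2$. Here we address both problems for every even $m$, using the trace formula.

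Write $m=2r$. As in \cite{Kap}, all fields are assumed to contain $\mu_{2m}$. Let $\zeta$ generate $\mu_m$. Over a local field, a \emph{parameter} is a $2n$-dimensional symplectic representation $\phi$ of the Weil--Deligne group, and $\cS_\phi$ is the component group of its centralizer in $\Sp_{2n}(\C)$. Call $\phi$ \emph{relevant} if $\det\tau$ is trivial on $\mu_r$ for each irreducible summand $\tau$. This is automatic for self-dual $\tau$, since $\zeta$ is a square. Call $\phi$ \emph{discrete} if it is a sum of distinct irreducible symplectic representations. For relevant $\phi$ write $\phi=\phi_0\oplus\rho\oplus\rho^\vee$ with $\phi_0$ discrete, and put
\[
e(\phi)=\det\rho(\zeta)\in\{\pm1\}.
\]

\begin{theo}[see Theorem~\ref{thm:LLC}]\label{A}
Let $F$ be a $p$-adic field, with $p$ arbitrary. There is a bijection $(\phi,\chi)\mapsto\pi(\phi,\chi)$ from pairs consisting of a relevant parameter and a character of $\cS_\phi$, to the irreducible genuine representations of $\Sp_{2n}^{(m)}$. It is characterized by character identities with the groups $\SO_{2n'+1}\times\SO_{2n''+1}$, $n'+n''=n$, and by the Langlands classification.
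\end{theo}

\begin{theo}[see Theorem~\ref{thm:global}]\label{B}
Let $F$ be a number field. Every irreducible summand of the genuine discrete spectrum of $\Sp_{2n}^{(m)}(\A)$ has a weak lift to $\GL_{2n}(\A)$, given by an Arthur parameter $\Psi$. For every discrete $\Psi$, the character of the corresponding part $R_\Psi$ of the spectrum is given by \eqref{eq:main}.
\end{theo}

\begin{theo}[see Theorem~\ref{thm:mult}]\label{C}
Let $\Psi=\Pi_1\boxplus\cdots\boxplus\Pi_l$, where the $\Pi_i$ are distinct cuspidal representations of symplectic type, with local parameters $\phi_{i,v}$. Then $R_\Psi=0$ unless every $\phi_v=\oplus_i\phi_{i,v}$ is relevant. In that case $R_\Psi$ is the multiplicity free sum of the representations $\otimes_v\pi(\phi_v,\chi_v)$ with
\[
\prod_v\chi_v(s_i)=\prod_ve(\phi_{i,v}),\qquad 1\le i\le l,
\]
where $s_i$ acts by $-1$ on $\phi_{i,v}$ and by $1$ on the other summands.
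\end{theo}

No condition is imposed on the local components of the $\Pi_i$. The sign $\prod_ve(\phi_{i,v})$ takes the place of the root number in \cite{GI}: when $m=2$, $e(\phi)$ is the quotient of the root numbers of $\phi$ and $\phi_0$. We do not treat odd $m$. We also do not prove the expected vanishing of $R_\Psi$ for non-discrete $\Psi$, nor do we compare the factors of our parameters with those of \cite{Kap} at the ramified places.

The proof has two main ingredients. The first is a transfer factor which is normalized along Steinberg's cross-section. This makes its descent to Lie algebras accessible for all even $m$ at once, including the case $4\mid m$. The second is a comparison of discrete spectra which uses only the regular elliptic terms of the trace formula. The local correspondence is then extracted from the global identity.

We owe a good deal to earlier work. Trace formulas for coverings of $\GL_n$ were compared by Flicker \cite{F1} and by Flicker and Kazhdan \cite{FK}. For $\SL_2^{(m)}$, transfer and the stabilization of the regular elliptic terms are unpublished results of Hiraga and Ikeda, described in \cite{L3}. In \cite{L3} Li determined the good elements of $\Sp_{2n}^{(m)}$, defined a calibrated stable conjugacy and constructed epipelagic packets. Our Lemma~\ref{lem:good} and the character $\omega_a$ below are versions of his constructions. Depth zero supercuspidal packets of tame coverings are studied in \cite{LZ}. For $m=2$ endoscopy is due to Li \cite{L1,L4} and Luo \cite{Lu2}, and we follow Li's reduction to the theorems of Waldspurger and Ng\^o. Very regular Iwahori functions were used to remove non-elliptic terms by Flicker \cite{F2}, in higher rank together with a supercuspidal component. We dispense with that component by combining them with Arthur's powers of a multiplier \cite[\S~II.15]{AC}. The local-global arguments of \S~\ref{sec:local} are modeled on \cite{FK,A4,L4}. Finally we use Arthur's classification for split $\SO_{2n+1}$ \cite{A4}; for the results on which it was conditional see \cite{AGIKMS,HD}.

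\section{Preliminaries}

\subsection{The groups}
The field $F$ is local of characteristic $0$ or a number field, and $\mu_{2m}\subset F$. In particular all archimedean places are complex. Fix an embedding $\mu_m\to\C^*$ and a nontrivial additive character $\psi$. For an \'etale algebra $K$ over a local field, $(\,,)_K$ is the Hilbert symbol of order $m$. Note that $(x,-1)_K=(x,x)_K=1$. Let $\vartheta=\gamma_\psi^r$, where $\gamma_\psi$ is the Weil factor. It is a sign depending on square classes, it is trivial if $4\mid m$, and
\begin{equation}\label{eq:theta}
\vartheta(xy)=\vartheta(x)\vartheta(y)(x,y)_F^{r^2}.
\end{equation}

Let $G$ be $\Sp_{2n}$ or its Siegel Levi subgroup $\GL_n$, with covering $\wG=G^{(m)}$. Let $B=TN$ be the upper triangular Borel subgroup and $W$ the Weyl group. The simple coroots of $\Sp_{2n}$ are $\alpha_i^\vee=h_i-h_{i+1}$ and $\alpha_n^\vee=h_n$. The dual group of $\wG$ is $\Sp_{2n}(\C)$, resp.\ $\GL_n(\C)$, with diagonal torus $\widehat T$. We let $H$ range over the split groups
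\[
\SO_{2n'+1}\times\SO_{2n''+1}\quad(n'+n''=n,\text{ ordered pairs}),\qquad\text{resp. }H=\GL_n.
\]
Test functions are smooth compactly supported measures, anti-genuine on coverings, and finite under a maximal compact subgroup at complex places. Orbital integrals $O(\cdot,f)$ and stable orbital integrals include the factor $|D|^{1/2}$, where $D$ is the Weyl discriminant. For a class function $\Theta$ put $\Theta^\natural=|D|^{1/2}\Theta$.

\subsection{Coverings}
We realize $\wG$ inside the covering $\widetilde{\GL}_{2n}$ of \cite{KP}, with the section $\s$ of \cite{BLS}. The following properties will be used (see also \cite[\S~1.4]{Kap}).
\begin{enumerate}[label=(C\arabic*),leftmargin=*]
\item $\s(ugu')=\s(u)\s(g)\s(u')$ for $u,u'\in N$. On $N$ and on the negative simple root groups, $\s$ is the canonical splitting.
\item For fixed $x\in F^*$, $\s$ is a homomorphism on monomial matrices with entries in $\pm x^\Z$.
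\item The factors of a Levi subgroup of $G$ commute in $\wG$, and $\s$ is the product of their sections. The factor $\GL_k$ of $\GL_k\times\Sp_{2n-2k}$ also commutes with $\widetilde{\GL}_{2n-2k}$.
\item On elements of $T$ with entries in $F^{*r}$, the map $t\mapsto\widehat t=\prod_{i\le n}\vartheta(t_i)\cdot\s(t)$ is a $W$-equivariant homomorphism. For $z\in F^{*r}$, $\widehat{zI_n}$ is central in $\GL_n^{(m)}$.
\item If $K$ is a maximal \'etale algebra of $2n\times 2n$ matrices, $k,\delta\in K^*$ and $\det\delta=1$, then $k\tilde\delta k^{-1}=(\delta,k)_K\tilde\delta$ \cite[Proposition~0.1.5]{KP}.
\end{enumerate}
On an invariant neighborhood of $0$ in the Lie algebra, we lift $\exp X$ to $\wG$ as the $m$-th power of any lift of $\exp(X/m)$.

\subsection{Representations}\label{sec:reps}
Let $F$ be $p$-adic. A representation and its character are denoted by the same letter, and $\times,\rtimes$ denote normalized induction. The elliptic pairing is $\langle\Theta,\Theta'\rangle=\int\Theta^\natural\overline{\Theta'^\natural}$. The integral is over regular elliptic classes, and the measure is locally the Haar probability measure of the torus. For $\GL_n$ we fix a unitary central character and divide by $F^{*r}$. We need the following facts on coverings.
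\begin{enumerate}[label=(R\arabic*),leftmargin=*]
\item Irreducible characters are functions, and $\pi^\natural$ is locally bounded. On elements of a Levi subgroup which contract the unipotent radical of $P$, $\pi^\natural$ is the normalized character of the Jacquet module $r_P(\pi)$. Casselman's criterion for square-integrability holds. See \cite[\S\S~2, 4]{L2} and \cite{Cas}.
\item An irreducible tempered representation is a summand of an induced representation $I(\sigma)$, with $\sigma$ square-integrable and unique up to conjugacy. We have $\dim\End I(\sigma)=[W(\sigma):W^0(\sigma)]$. Here $W(\sigma)$ is the stabilizer of $\sigma$, and $W^0(\sigma)$ is generated by the reflections in $W(\sigma)$ for which the corank one induction is irreducible \cite{L2,Lu1}.
\item Summands of $I(\sigma)$ and $I(\sigma')$ are orthogonal unless $\sigma,\sigma'$ are conjugate. In corank one, the summands of a reducible $I(\sigma)$ have nonzero norm. A square-integrable $\pi$ has norm $1$. It has a pseudo-coefficient $f_\pi$, with $\Theta(f_\pi)=\langle\Theta,\pi\rangle$ and $f_\pi(1)>0$. These follow from the local trace formula and the trace Paley--Wiener theorem for coverings \cite{L2}, as in \cite[\S\S~5--6]{A3}.
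\item The Langlands classification holds \cite{BJ}. The constituents of a standard module other than its Langlands quotient have exponents of strictly smaller norm.
\end{enumerate}

Fix a regular elliptic $X$ in the Lie algebra. For a character $\Theta$, the sum of its values over the classes in the stable class of $\exp(\varpi^{2j}X)$ is a polynomial in $q^j$, for large $j$. Let $d(\Theta)$ be its constant term multiplied by $(-1)^l$, where $l$ is the semisimple rank. The covering splits near $1$. Hence the germ expansion of $f_\pi$ and Rogawski's formula for the germ of the identity \cite{R} give, on $\wG$ as on $H$,
\begin{equation}\label{eq:d}
d(\pi)>0\qquad\text{for square-integrable }\pi.
\end{equation}

\subsection{Unramified representations}\label{sec:unr}
Assume $|m|=1$ and $\psi$ is unramified. Consider $\wG$, or a product of split odd orthogonal and general linear groups of rank $n$, or a Levi subgroup of one of these. For $\lambda\in Y=\Z^n=X^*(\widehat T)$, let $z_\lambda=\lambda(\varpi)$ in the linear case and $z_\lambda=\widehat{\lambda(\varpi)^r}$ on coverings. Let $\mathcal I$ be the Iwahori subgroup.

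The Iwahori--Hecke algebra is the affine Hecke algebra with parameter $q$ attached to the dual group \cite{Sa,Mc}. It contains $\C[Y]=\C[\widehat T]$, with basis $\theta_\lambda$, and $\theta_\lambda$ acts on $\pi^{\mathcal I}\cong r_B(\pi)^{T(\cO)}$ by $z_\lambda$. The eigenvalues $t\in\widehat T$ are the \emph{weights} of $\pi$. For spherical $\pi$ their conjugacy class is the Satake parameter $c(\pi)$, as in \cite[\S~1.6]{Kap}.
\begin{enumerate}[label=(I\arabic*),leftmargin=*]
\item For strictly dominant $\lambda$, $\theta_\lambda$ is supported on $\mathcal Iz_\lambda\mathcal I$. Each element of this set is conjugate into $z_\lambda T(\cO)$. If $u\in T(\cO)$, and $u$ is an $r$-th power in the case of a covering, then $O(z_\lambda u,\theta_\lambda)=1$ when $T(\cO)$ has volume $1$. This is the computation of \cite{Cas,F2}, which only involves conjugation by $\mathcal I$.
\item Suppose that an irreducible $\pi$ has a weight $t$ with $\log|t|$ dominant. Then $\pi$ is spherical, and the multiplicity of $t$ is the order of its stabilizer in the Weyl group.
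\end{enumerate}
For (I2), embed $\pi$ in the principal series of $t$. The derived group of the dual group is simply connected, so by Kato's criterion \cite[Theorem~2.4]{Kat} the contragredient principal series is generated by its spherical vector. Thus $\pi$ is the spherical constituent, and no other constituent has the weight $t$.

\subsection{Orthogonal groups}\label{sec:Arthur}
We recall the results of \cite{A4}. For a tempered parameter $\phi$, the sum $S\Theta_\phi$ of the characters in its packet on $\SO_{2n+1}$ is stable. It is compatible with parabolic induction, by which we define $S\Theta_\phi$ in general. Over a $p$-adic field the $S\Theta_\phi$ with $\phi$ discrete form an orthogonal basis of the stable $L^2$-functions on the elliptic set, and $\|S\Theta_\phi\|^2=|\cS_\phi|/2$ for $n>0$.

A global \emph{Arthur parameter} for $\GL_n$ is a formal sum $\Psi=\boxplus_i\Pi_i[b_i]$ of degree $n$, with $\Pi_i$ unitary cuspidal. It is discrete if it has one summand. For $G=\Sp_{2n}$ we take sums of degree $2n$ of the form $\Psi_0\boxplus\Psi_1\boxplus\Psi_1^\vee$, where $\Psi_0$ is a sum of distinct summands of symplectic type. Such a sum is discrete if $\Psi_1=0$. By the theorem of Jacquet and Shalika, $\Psi$ is determined by almost all of its Satake parameters $c(\Psi)$.

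The discrete spectrum of $\SO_{2n+1}$, and the discrete part $S_\disc$ of its stable trace formula, decompose over Arthur parameters \cite[\S\S~3.3--3.4]{A4}. If $\Psi$ is discrete with $l$ summands then \cite[Theorem~4.1.2]{A4}
\begin{equation}\label{eq:SMF}
\tau(\SO_{2n+1})^{-1}S_{\disc,\Psi}=2^{-l}\varepsilon(\Psi)\bigotimes_vS\Theta_{\Psi_v}.
\end{equation}
Here $\tau(\cdot)$ is the Tamagawa number and $S\Theta_{\Psi_v}$ is Arthur's stable character. The sign $\varepsilon(\Psi)=\varepsilon_\Psi(s_\Psi)$ is $1$ if $\Psi$ is generic, i.e., if all $b_i=1$.

\section{Transfer}

\subsection{The transfer factor}\label{sec:factor}
Let $G=\Sp_{2n}$, and let $g^\dagger$ be the adjoint of a matrix for the symplectic form. For regular semisimple $\delta\in G(F)$, the algebra $K=F[\delta]$ has the involution $\bar k=k^\dagger$, with fixed algebra $K^\sharp$. The centralizer of $\delta$ is $K^1=\{k:k\bar k=1\}$. The stable class of $\delta$ consists of the elements $g\delta g^{-1}\in G(F)$ with $g\in\GL_{2n}(F)$. Its conjugacy classes are parameterized by $g^\dagger g\in K^{\sharp*}/N_{K/K^\sharp}K^*$. Put
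\[
A(\delta)=\{a\in K^1:a^m=\delta^2\}.
\]

Let $\gamma=(\gamma',\gamma'')\in H(F)$ have eigenvalues $1,a_i^{\pm1}$ and $1,b_j^{\pm1}$. Call $\gamma$ \emph{$G$-regular} if the numbers $a_i^{\pm r},-b_j^{\pm r}$ are distinct, and write $\gamma\mapsto\delta$ if they are the eigenvalues of $\delta$. In this case the $a_i^{\pm1},b_j^{\pm1}$ define an element $a\in A(\delta)$, and the centralizer of $\gamma$ is identified with $K^1$. Conversely, for $a\in A(\delta)$ we have $\delta=\epsilon a^r$ with $\epsilon^2=1$, and the parts $\epsilon=1$, $\epsilon=-1$ of $a$ determine $\gamma'$, $\gamma''$. Thus $A(\delta)$ parameterizes the pairs $(H,\gamma)$ with $\gamma\mapsto\delta$, up to stable conjugacy.

Call $\delta$ \emph{good} if $K^1$ centralizes its lifts to $\wG$. Genuine class functions vanish at the other regular elements.

\begin{lemma}\label{lem:good}
The element $\delta$ is good (over a number field: good at every place) if and only if $A(\delta)\ne\emptyset$.
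\end{lemma}
\begin{proof}
By (C5) and the identity $(\delta,k/\bar k)_K=(\delta^2,k)_K$, being good means $\delta^2\in K^{*m}$. Since $-1=\zeta^r$, this means $\delta\in K^{*r}$. The last condition satisfies the Hasse principle, because $\mu_r\subset F$. If $\delta=b^r$ then $(b\bar b)^r=1$, so $b\bar b=z^2$ with $z\in K^\sharp$ and $z^m=1$. Then $b/z\in A(\delta)$.
\end{proof}

Now let $F$ be local. For $a=b/\bar b\in K^1$ define a quadratic character of $K^{\sharp*}$ by
\[
\omega_a(\nu)=(b\bar b,\nu)_{K^\sharp}^r.
\]
It is independent of $b$ and multiplicative in $a$. For $a\in A(\delta)$ and $k\in K^*$,
\begin{equation}\label{eq:norm}
\omega_a(k\bar k)=(b\bar b,k)_K^r=(a,k)_K^r=(\delta,k)_K.
\end{equation}

Let $w_i=x_{\alpha_i}(1)x_{-\alpha_i}(-1)x_{\alpha_i}(1)$, $w_*=w_1\cdots w_n$ and $\Sigma=Nw_*N$. Steinberg's section $\Sigma_0=\prod_ix_{\alpha_i}(F)w_i$ consists of regular elements and meets each fiber of the characteristic polynomial once. Every element of $\Sigma$ is $N$-conjugate into $\Sigma_0$ \cite{St,HL}. For $\gamma\mapsto\delta$, write $\delta=g\delta_0g^{-1}$ with $\delta_0\in\Sigma$ and $g\in\GL_{2n}(F)$. Let $a\in A(\delta_0)$ correspond to $\gamma$, and define a lift of $\delta$ by
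\begin{equation}\label{eq:ell}
\ell_\gamma(\delta)=\vartheta(\det(1+a))\,\omega_a(g^\dagger g)\,g\,\s(\delta_0)\,g^{-1}\in\wG.
\end{equation}
By (C1), (C5) and \eqref{eq:norm} this is independent of $\delta_0$ and $g$. It commutes with conjugation by $G(F)$. Note that $\det(1+a)$ is the spinor norm of $\gamma$, so the first factor is locally constant on $H(F)$. The \emph{transfer} of a test function $f$ is
\begin{equation}\label{eq:transfer}
f^H(\gamma)=|r|^{n/2}\sum_{\gamma\mapsto\delta}O(\ell_\gamma(\delta),f),
\end{equation}
where $\delta$ varies over conjugacy classes, and the same measure is used on both copies of $K^1$.

Suppose $\delta$ is good and elliptic, so that $K=\prod_{i\in I}K_i$ with each $K_i/K_i^\sharp$ a quadratic field extension. Then $A(\delta)$ is a torsor under $\{\pm1\}^I$, since $K_i^1\cap\mu_m=\{\pm1\}$. For $\xi\in\{\pm1\}^I$,
\begin{equation}\label{eq:kappa}
\omega_{\xi a}=\omega_a\prod_{\xi_i=-1}\sgn_{K_i/K_i^\sharp}.
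\end{equation}

\subsection{Levi subgroups}
A regular semisimple $y\in\GL_k(F)$ is good in $\GL_k^{(m)}$ if and only if $y\in F[y]^{*r}$, again by (C5).

\begin{lemma}\label{lem:Levi}
There is a conjugation equivariant lift $y\mapsto\widehat y$ of the good regular elements of $\GL_k(F)$, which agrees with \textup{(C4)} on diagonal matrices, with the following properties.
\begin{enumerate}[leftmargin=*]
\item If $\gamma\mapsto\delta=(y,\delta_1)\in\GL_k\times\Sp_{2n-2k}$, and $\gamma_1$ is the part of $\gamma$ corresponding to $\delta_1$, then $\ell_\gamma(\delta)=\widehat y\,\ell_{\gamma_1}(\delta_1)$.
\item $\widehat{zy}=\widehat z\,\widehat y$ for scalars $z\in F^{*r}$, and $\widehat{\diag(y_1,y_2)}=\widehat y_1\widehat y_2$.
\end{enumerate}
Moreover $\ell_{(\gamma'',\gamma')}(-\delta)=\s(-1)\ell_{(\gamma',\gamma'')}(\delta)$.
\end{lemma}
\begin{proof}
Let $x=\det y$ and $w_*=w'w_kw''$. After conjugation $y$ is a companion matrix in $N_kw'h_k(x)N_k$, where $N_k=N\cap\GL_k$. Assume $k<n$. Let $\delta_0$ be the point of Steinberg's section of $\Sp_{2n-2k}$ in the stable class of $\delta_1$, and let $u=\diag(x^{-1}I_{n-k},I_{n-k})$. Then $uw''u^{-1}=h_{k+1}(x^{-1})w''$. By (C3) and \eqref{eq:ell} it suffices to treat $\delta_1=u\delta_0u^{-1}$.

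The element $p=\alpha_k^\vee(x)x_{-\alpha_k}(-x)$ is $\left(\begin{smallmatrix}x&0\\-1&x^{-1}\end{smallmatrix}\right)$ in the $\SL_2$ of $\alpha_k$, so it lies in $Nw_kN$. Hence
\[
\delta^+=\big(y\,h_k(x)^{-1}\big)\cdot p\cdot\big(h_{k+1}(x)\,\delta_1\big)\in\Sigma.
\]
The lengths of the Weyl elements add. So by (C1) and (C2), $\s(\delta^+)$ is $\s(y)\s(\delta_1)$ times the canonical lift of an element of the lower unipotent radical. Since $\delta$ is regular, this last factor can be removed by conjugation. Therefore
\[
\ell_\gamma(\delta)=\vartheta(\det(1+a))\,\s(y)\s(\delta_1).
\]
Write $a=(t,a_1)$ and $b=\det(1+a_1)$. Then $x=\pm(\det t)^r$, and $\det(1+a)=b\det t$ up to squares. By \eqref{eq:theta}, $\vartheta(\det(1+a))=\vartheta(x)\vartheta(b)(b,x)_F^r$. On the other hand $u^\dagger u=x^{-1}$ and $u\s(\delta_0)u^{-1}=\s(\delta_1)$, whence $\ell_{\gamma_1}(\delta_1)=\vartheta(b)(b,x)_F^r\s(\delta_1)$. This proves (1) with
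\begin{equation}\label{eq:hat}
\widehat y=\vartheta(x)\s(y),\qquad y\in N_kw'h_k(x)N_k.
\end{equation}
For $k=n$ omit the third factor of $\delta^+$. Formula \eqref{eq:hat} defines $\widehat y$ for all good regular $y$, and (1) implies the compatibility with blocks.

The element $w'h_k(x)z$ is conjugate to $w'h_k(xz^k)$ by a diagonal matrix whose entries are powers of $z$. So (C4) and \eqref{eq:hat} give $\widehat{zy}=\widehat z\,\widehat y$. Finally $w_*$ permutes the $2n$ coordinate lines cyclically. Hence $-w_*$ is conjugate to $w_*$ by a diagonal similitude with entries $\pm1$, and the last assertion follows from (C2) and $\omega_a(-1)=1$.
\end{proof}

For $G=H=\GL_n$, call $\gamma$ $G$-regular if $\delta=\gamma^r$ is regular semisimple. We then write $\gamma\mapsto\delta$, put $\ell_\gamma(\delta)=\widehat\delta$, and define $f^H$ by \eqref{eq:transfer}.

\subsection{Transfer and the fundamental lemma}
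\begin{theorem}\label{thm:transfer}
\begin{enumerate}[leftmargin=*]
\item The function $f^H$ is the stable orbital integral of a test function on $H(F)$, again denoted $f^H$.
\item At almost all places of a number field, the unit of the spherical Hecke algebra of $\wG$ transfers to the unit of $H$.
\end{enumerate}
\end{theorem}

We use the following results on Lie algebras over $p$-adic fields. Smooth transfer holds for every endoscopic datum, and for the non-standard pair $(\mathfrak{sp}_{2k},\mathfrak{so}_{2k+1})$. For large $p$ and unramified data, so does the fundamental lemma \cite{N,CHL,W1,W2}. On a quasi-split Lie algebra the Langlands--Shelstad factor is constant along a Kostant section \cite{Ko2}. In the fundamental lemma it equals $1$ along an integral Kostant section.

\subsection{Proof of Theorem~\ref{thm:transfer}}
\subsubsection{Reductions}\label{sec:reductions}
If $F=\C$ then $\ell_\gamma(\delta)=\delta$. The Fourier transform of $f^H$ at a character of the torus vanishes unless the character has the form $\mu^r$. In that case it is the trace of $f$ on the principal series of $\mu$, times the value of $\mu$ at $(1,\ldots,1,-1,\ldots,-1)$, with $n''$ signs. So (1) follows from the trace Paley--Wiener theorem \cite{CD}.

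Let $F$ be $p$-adic. For $\GL_n$, Lemma~\ref{lem:Levi}(2) lets us translate $f$ until all eigenvalues on its support have absolute value less than $1$. Centralizers are then the same as in $\Sp_{2n}$ and $\SO_{2n+1}$, and the argument below applies. Part (2) for $\GL_n$ follows from the symplectic case by taking constant terms.

Thus let $G=\Sp_{2n}$. Fix a semisimple $\sigma\in H(F)$ with quasi-split connected centralizer $H_\sigma$. By \cite[Lemma~2.2.A]{LS2} and \cite[I.4.8]{MW2}, it suffices to show that $Y\mapsto f^H(\sigma\exp Y)$ is a stable orbital integral on $\mathfrak h_\sigma$ near $0$.

\subsubsection{Descent}
Let $\gamma=\sigma\exp Y$. The classes $\delta$ with $\gamma\mapsto\delta$ are represented by the elements $\eta\exp X$. Here $\eta$ varies over the finitely many classes corresponding to $\sigma$, and $X$ over the classes in $\mathfrak g_\eta$ corresponding to $rY$. We have $a=s\exp(X/r)$ and $\eta=\epsilon s^r$, where the eigenvalues of $s$ come from $\sigma$. Also $\omega_a=\omega_s$, because $\exp(X/r)$ is a square in $K^1$.

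Let $\eta_0\exp E$ be the Jordan decomposition of the point of $\Sigma_0$ corresponding to $\sigma$. Then $E$ is regular nilpotent in $\mathfrak g_{\eta_0}$. Define $\tilde\eta_0$ by $\s(\eta_0\exp E)=\tilde\eta_0\exp E$. Let $X_0$ range over a Kostant section through $E$. The map $(x,X_0)\mapsto x\eta_0\exp(X_0)x^{-1}$ is submersive at $(1,E)$, and $\s$ is continuous on $\Sigma_0$. Hence for small $Y$, $\s(\delta_0)$ is $G(F)$-conjugate to $\tilde\eta_0\exp X_0$, where $X_0$ is the point of this Kostant section corresponding to $rY$.

Decompose $F^{2n}=V_+\oplus V_-\oplus V$, where $V_\pm=\ker(\eta_0\mp1)$, and put $L=F[\eta_0|_V]$. For each $\eta$ fix $g_0\in\GL_{2n}(F)$, isometric on $V_\pm$, with $g_0\eta_0g_0^{-1}=\eta$. Put $\tilde\eta=g_0\tilde\eta_0g_0^{-1}$. The commutator with $\tilde\eta_0$ is a character of the centralizer of $\eta_0$ in $\GL_{2n}(F)$, and by (C5) it equals $(\eta_0,\det_L(\cdot))_L$. So if $g$ takes $(\eta_0,X_0)$ to $(\eta,X)$,
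\begin{equation}\label{eq:descent}
\ell_\gamma(\eta\exp X)=\vartheta_\sigma\,\Delta(Y,X)\,\tilde\eta\exp X,\qquad
\Delta(Y,X)=\omega_s(g^\dagger g)\,(\eta_0,\det\nolimits_L(g_0^{-1}g))_L,
\end{equation}
where $\vartheta_\sigma$ is the value of $\vartheta$ on the spinor norm of $\sigma$. By Harish-Chandra's compactness lemma there are $f_\eta\in C_c^\infty(\mathfrak g_\eta)$ such that for small $Y$,
\[
f^H(\sigma\exp Y)=\sum_\eta\sum_X\Delta(Y,X)^{-1}O(X,f_\eta).
\]
The inner sum is the normalized integral of $\Delta^{-1}f_\eta$ over the $F$-points of a geometric orbit. It may therefore be computed with the derived group of $G_\eta$.

Let $\mathfrak h'$ be obtained from $\mathfrak h_\sigma$ by replacing the odd orthogonal factors with symplectic ones. Part (1) now follows from this claim: \emph{up to the center of $\mathfrak g_\eta$, $\mathfrak h'$ is endoscopic for the derived group of $G_\eta$, and $\Delta$ is a constant multiple of the Langlands--Shelstad factor.} Replacing the endoscopic element $\kappa$ by $\kappa^{-1}$ is harmless, so we ignore inversions. The group $G_\eta$ is the product of $\Sp(V_+)$, $\Sp(V_-)$ and a unitary group over $L/L^\sharp$, and we check the claim on each factor.

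\subsubsection{The symplectic factors}
On $V_\pm$ the eigenvalues of $s$ lie in $\mu_m\subset F$, and they determine $\epsilon$. The eigenvalue $1$ contributes a symplectic factor to $\mathfrak h'$, the eigenvalue $-1$ an even orthogonal factor, and any other pair $\xi^{\pm1}$ a general linear factor. This is the endoscopic algebra of the element $\kappa$ of the dual orthogonal group with the eigenvalues of $s$. The attached character of $K^{\sharp*}/NK^*$ is $\prod_{s_i=-1}\sgn_{K_i/K_i^\sharp}$. This equals $\omega_s$, since $\xi$ is a square. As $\Delta(Y,X_0)=1$, the claim holds here.

\subsubsection{The unitary factor}
Let $L'=L[s]$, an algebra with involution which depends only on $\sigma$. The corresponding factor of $\mathfrak h_\sigma$ is unitary over $L'/L'^\sharp$. Regarding multiplicative groups as tori over $F$, we have an exact sequence
\[
1\to D\to L'^*\to Q\to1,\qquad Q=\{(\nu,z)\in L'^{\sharp*}\times L^*:N_{L'^\sharp/L^\sharp}\nu=z\bar z\},
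\]
where $x\mapsto(x\bar x,N_{L'/L}x)$. The torus $D$ is the abelianization of the proposed endoscopic group of $\SU(V)$.

For a torus $D$ let $D^\vee=X^*(D)\otimes\mathbb G_m$. The dual sequence is $1\to Q^\vee\to L'^*\to D^\vee\to1$, where $Q^\vee$ is generated by $L'^{\sharp*}$ and $L^*$. Write $s=b/\bar b$ with $b\in L'^*$. Then
\[
b^m=\epsilon(b\bar b)^r\cdot\eta_0\in Q^\vee(F).
\]
So the image $\kappa$ of $b$ in $D^\vee$ is a Galois invariant element of $X^*(D)\otimes\mu_m\subset\widehat D$. Take two eigenlines with the same eigenvalue of $\eta_0$. The value of the corresponding coroot on $\kappa$ is the ratio of the eigenvalues of $s$. Hence $\kappa$ defines the required endoscopic algebra.

The class $\partial\kappa\in H^1(F,X^*(Q)\otimes\mu_m)$ is the Kummer class of $b^m$. Connecting maps are adjoint under local duality, so for $(\nu,z)\in Q(F)$,
\begin{equation}\label{eq:duality}
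\langle\partial(\nu,z),\kappa\rangle=(b\bar b,\nu)_{L'^\sharp}^r\,(\eta_0,z)_L.
\end{equation}
By \eqref{eq:descent}, $\Delta(Y,X)$ is the right side of \eqref{eq:duality} evaluated at the pair
\[
q(Y,X)=\big(N_{K^\sharp/L'^\sharp}(g^\dagger g),\ \det\nolimits_L(g_0^{-1}g)\big).
\]

We compare this with the quotient of the Langlands--Shelstad factors of two pairs $(Y_1,X_1)$ and $(Y_2,X_2)$, computed with the embeddings of tori given by the Kostant section. The terms which involve only the quasi-split group cancel, by \cite{Ko2}. There remains the term $\Delta_1$ of \cite[\S~3.4]{LS1}. Since $\kappa\in\widehat D$, it is the pairing of $\kappa$ with the image of the relative invariant in $H^1(F,D)$.

To find this image fix an $L$-linear isometry $\iota:V\to g_0V$ over $\bar F$, which defines the inner twist. Choose $k\in(K\otimes\bar F)^*$ with $gk^{-1}\in\iota\SU(V)$. Then $k\bar k=g^\dagger g$, and $N_{K/L}k$ is a fixed multiple of $\det_L(g_0^{-1}g)$. The cochain of \cite[\S~3.4]{LS1} is the coboundary of $k$, times a scalar cochain depending only on $\iota$. Thus the image in question is the coboundary of $N_{K_1/L'}k_1/N_{K_2/L'}k_2$, namely $\partial(q(Y_1,X_1)/q(Y_2,X_2))$. By \eqref{eq:duality} the quotient of the factors is $\Delta(Y_1,X_1)/\Delta(Y_2,X_2)$. This proves the claim and part (1).

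We record one special case. The unipotent element $\prod_ix_{-\alpha_i}(-1)$ lies in $\Sigma$, and by (C1) $\s$ gives its canonical lift. So for $\sigma=1$ and $n''=0$ we have $\tilde\eta_0=1$, and
\begin{equation}\label{eq:near1}
\ell_\gamma(\exp X)=\exp X\qquad(\gamma\text{ near }1).
\end{equation}
By Lemma~\ref{lem:Levi} the same holds for $\GL_n$.

\subsubsection{The unit}
Let $p$ be large. Both sides vanish unless $\gamma$ is compact, so let $\gamma=\sigma\exp Y$ be its topological Jordan decomposition. The point $\delta_0\in\Sigma_0$ is a product of integral unipotent elements. Hence $\s(\delta_0)$ is its image under the splitting of $G(\cO)$. Write $\delta_0=\eta_0\exp X_0$ in the same way. Then $G_{\eta_0}$ is reductive over $\cO$. The reduction of $X_0$ is regular nilpotent, so $X_0$ is $G_{\eta_0}(\cO)$-conjugate into an integral Kostant section.

By \cite[Proposition~7.1]{Ko1}, the stable conjugates of $\eta_0$ in $G(\cO)$ are $G(\cO)$-conjugate to it. Formula \eqref{eq:descent} remains valid with $g_0=1$, and therefore
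\[
f^H(\gamma)=\vartheta_\sigma\sum_X\Delta(Y,X)^{-1}O(X,1_{\mathfrak g_{\eta_0}(\cO)}),\qquad\Delta(Y,X_0)=1.
\]
Suppose $H_\sigma$ is unramified. We may take $\sigma\in H(\cO)$, so $\vartheta_\sigma=1$. The standard and non-standard fundamental lemmas turn the sum into the stable orbital integral of $1_{\mathfrak h_\sigma(\cO)}$ at $Y$. By descent on $H$ \cite[\S~5]{W2} this is the stable orbital integral of the unit at $\gamma$.

Otherwise one of the $(-1)$-eigenspaces of $\sigma$ has a discriminant of odd valuation, and no stable conjugate of $\gamma$ lies in $H(\cO)$. An integral similitude of the corresponding $V_\pm$, whose factor is a non-square unit, preserves $1_{\mathfrak g_{\eta_0}(\cO)}$ and changes the sign of $\Delta$. So the sum vanishes as well.\qed

\subsection{Transfer of characters}\label{sec:characters}
For a stable virtual character $\Xi$ of $H(F)$ put $\T(\Xi)(f)=\Xi(f^H)$. We write $\T(\phi',\phi'')=\T(S\Theta_{\phi'}\otimes S\Theta_{\phi''})$. For $\GL_n$ we identify a parameter $\tau$ with its standard module. The map $\gamma\mapsto\delta$ has Jacobian $|r|^n$, so by Weyl's integration formula
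\begin{equation}\label{eq:character}
\T(\Xi)^\natural(\tilde\delta)=|r|^{-n/2}\sum_{\gamma\mapsto\delta}\frac{\tilde\delta}{\ell_\gamma(\delta)}\,\Xi^\natural(\gamma).
\end{equation}
In particular $\T(\tau)=0$ unless $\det\tau$ is trivial on $\mu_r$. For such a character $\tau$ of $\GL_1$, $\T(\tau)$ is irreducible by the Stone--von Neumann theorem, since $[F^*:F^{*r}]=r^2/|r|$.

Lemma~\ref{lem:Levi} and the equality $-t^r=(\zeta t)^r$ give $\T(\tau_1\oplus\tau_2)=\T(\tau_1)\times\T(\tau_2)$ and
\begin{equation}\label{eq:induction}
\begin{split}
\T(\phi'\oplus\tau\oplus\tau^\vee,\phi'')&=\T(\tau)\rtimes\T(\phi',\phi''),\\
\T(\phi',\phi''\oplus\tau\oplus\tau^\vee)&=\det\tau(\zeta)\,\T(\tau)\rtimes\T(\phi',\phi'').
\end{split}
\end{equation}
The lemma also shows that the Weyl element takes $\T(\tau)$ to $\T(\tau^\vee)$, and that translation by $\s(-1)$ takes $\T(\phi',\phi'')$ to $\T(\phi'',\phi')$.

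Let $\phi=\phi'\oplus\phi''$ and let $s\in\cS_\phi$ be the class of $(1,-1)$. By \eqref{eq:induction}, $\T(\phi',\phi'')=0$ unless $\phi$ is relevant. For relevant $\phi$ it shows that $\T_{\phi,s}=e(\phi'')\T(\phi',\phi'')$ depends only on $\phi$ and $s$. Define
\[
\Theta_{\phi,\chi}=|\cS_\phi|^{-1}\sum_{s\in\cS_\phi}\chi(s)\T_{\phi,s}.
\]

\begin{lemma}\label{lem:orth}
Let $F$ be $p$-adic. The functions $\T(\phi',\phi'')$, with both $\phi'$ and $\phi''$ discrete, form an orthogonal basis of the genuine $L^2$ class functions on the elliptic set of $\Sp_{2n}^{(m)}$. Their squared norms are $|\cS_{\phi'}||\cS_{\phi''}|$. For $\GL_n^{(m)}$ and each unitary central character, the nonzero $\T(\tau)$ with $\tau$ square-integrable form an orthonormal basis.
\end{lemma}
\begin{proof}
Fix a good elliptic stable class. It contains $2^{|I|}$ classes $\delta$ and is the image of $2^{|I|}$ pairs $(H,\gamma)$. By \eqref{eq:kappa} the matrix $(\tilde\delta/\ell_\gamma(\delta))$ is the character table of $\{\pm1\}^I$, up to multiplying rows and columns by roots of unity. The stable class of $\gamma$ contains $2^{|I|}/\tau(H)$ classes, where $\tau(H)=4$ if $n'n''>0$ and $\tau(H)=2$ otherwise. So by \eqref{eq:character} the map $(\Xi_H)\mapsto\sum_H\T(\Xi_H)$ on stable $L^2$-functions is onto, and $\|\sum\T(\Xi_H)\|^2=\sum\tau(H)\|\Xi_H\|^2$. Now use \S~\ref{sec:Arthur}.

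For $\GL_n$ we have $\T(\tau)^\natural(\widehat{\gamma^r})=r|r|^{-n/2}\tau^\natural(\gamma)$ on an elliptic torus $E^*$, and $[E^*:E^{*r}]=r^2|r|^{-n}$. The assertion follows from the linear case.
\end{proof}

\section{The trace formula}

\subsection{The main identity}
Let $F$ be a number field. Put $A_\infty=\R_{>0}$ for $\GL_n$ and $A_\infty=1$ otherwise. Let $R$ be the genuine discrete spectrum of $G(F)A_\infty\backslash\wG(\A)$. Let $R_\Psi$ be the sum of its irreducible summands whose Satake parameters are $c(\Psi)$ almost everywhere.

\begin{theorem}\label{thm:global}
We have $R=\bigoplus_\Psi R_\Psi$, the sum being over all Arthur parameters. If $\Psi$ is discrete with $l$ summands and $G=\Sp_{2n}$, then
\begin{equation}\label{eq:main}
\tr R_\Psi=2^{-l}\sum_{\Psi=\Psi'\boxplus\Psi''}\varepsilon(\Psi')\varepsilon(\Psi'')\bigotimes_v\T(S\Theta_{\Psi'_v}\otimes S\Theta_{\Psi''_v}).
\end{equation}
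If $G=\GL_n$ and $\Psi$ is the parameter of a discrete representation $\Pi$ trivial on $A_\infty$, then $\tr R_\Psi=\bigotimes_v\T(\Pi_v)$.
\end{theorem}

\subsection{Elliptic terms}
For $\wG$ or $H$, let $J_\el(f)$ be the integral over the diagonal of the part of the automorphic kernel given by the $G$-regular elliptic elements. We use Tamagawa measures on tori.

\begin{proposition}\label{prop:ell}
For $G=\Sp_{2n}$ we have $J_\el(f)=\sum_H\sum_\gamma f^H(\gamma)$, where $\gamma$ varies over the $G$-regular elliptic stable classes of $H(F)$. For $G=\GL_n$ we have $J_\el(f)=J_\el(f^H)$.
\end{proposition}
\begin{proof}
Fix an elliptic $\delta_0\in\Sigma_0(F)$. By Lemma~\ref{lem:good} its stable class contributes to neither side unless $A(\delta_0)\ne\emptyset$. In that case $A(\delta_0)$ is a torsor under $\{\pm1\}^I$. As $\delta_0$ is a product of rational unipotent elements, $(\s_v(\delta_0))_v$ is its rational lift. By the product formulas for $\vartheta$ and the Hilbert symbol, $(\ell_\gamma(\delta))_v$ is then the rational lift of $\delta$, for all rational $\gamma\mapsto\delta$.

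The adelic classes in the stable class are indexed by $\A_{K^\sharp}^*/N\A_K^*$, and finitely many of them meet the support of $f$. By class field theory the rational classes inject into this group, as the common kernel of the characters $\sgn_{K_i/K_i^\sharp}$. So by \eqref{eq:kappa} the sum of $f^H(\gamma)$ over $A(\delta_0)$ is $2^{|I|}\sum_\delta O(\delta,f)$, summed over the rational classes. The Tamagawa number of $K^1$ is $2^{|I|}$, and the first identity follows.

For $\GL_n$, the map $\gamma\mapsto\gamma^r$ is $r$-to-one onto the everywhere good elliptic classes. This factor cancels the Jacobian of $z\mapsto z^r$ on $A_\infty$.
\end{proof}

For $G=\Sp_{2n}$, $\tau(H)\sum_\gamma f^H(\gamma)$ is the stable $G$-regular elliptic term of $H$. Inverting the stabilization \cite{Ko1}, we write it as a linear combination of the terms $J_\el$ of $H$ and of its iterated elliptic endoscopic groups. These are products of split odd orthogonal groups. In both cases we obtain an identity
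\begin{equation}\label{eq:geom}
\sum_{j\ge0}c_jJ_\el^{G_j}(f_j)=0,\qquad G_0=\wG,\quad f_0=f,\quad c_0=-1,
\end{equation}
where the $G_j$ with $j>0$ are linear and the $f_j$ are iterated transfers. The distribution $S_\disc$ is defined from the discrete parts $I_\disc$ of the trace formulas by the same recursion. Hence for $G=\Sp_{2n}$,
\begin{equation}\label{eq:recursion}
\sum_{j>0}c_jI_\disc^{G_j}(f_j)=\sum_H\tau(H)^{-1}S_\disc^H(f^H),
\end{equation}
compatibly with the decomposition by Satake parameters and infinitesimal characters.

\subsection{Passage to the discrete spectrum}
The dual groups of the $G_j$ share the torus $\widehat T$. We regard their Satake parameters and infinitesimal characters $\nu$ modulo $W$, after multiplying the infinitesimal characters of $\wG$ by $r$. By \S~\ref{sec:reductions}, transfer commutes with $W$-invariant multipliers.

Below, $\sigma$ denotes a unitary discrete automorphic representation of a standard Levi subgroup $M$ of some $G_j$. Call a family $c=(c_v)$ \emph{embedded} if it agrees almost everywhere with $c(\sigma)$, for some $\sigma$ with $M\ne G_j$. Let $S$ be a finite set of places outside which the $f_j$ are units, the data are unramified and Theorem~\ref{thm:transfer}(2) holds.

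\begin{proposition}\label{prop:limit}
Suppose $c=(c_v)_{v\notin S}$ is not embedded, and fix $\nu_0$. Let $R_j^0$ be the part of the discrete spectrum of $G_j$ with infinitesimal character $\nu_0$ and Satake parameter $c_v$ at every $v\notin S$. Then $\sum_{j\ge0}c_j\tr R_j^0(f_j)=0$.
\end{proposition}
\begin{proof}
We only consider those $\sigma$ which are unramified outside $S$, except that Iwahori level is allowed on the set $V$ chosen below, and for which $I(\sigma)$ has vectors of the level at $S$ and the archimedean types of $f_j$. Those with $\nu(\sigma)$ bounded lie in finitely many compact families of unitary twists.

\emph{Step 1: the multiplier.} All the $\nu(\sigma)$ lie in a closed set $\mathcal N$ of hermitian infinitesimal characters with bounded real part, and we may assume $\nu_0\in\mathcal N$. There is a $W$-invariant Paley--Wiener function $\alpha$ with $\alpha(\nu_0)=1$ and $0\le\alpha<1$ elsewhere on $\mathcal N$ (cf.\ \cite[\S~II.15]{AC}). Indeed, choose such a function $\beta$ which is real on $\mathcal N$, with $\beta(\nu_0)=1$. Choose a polynomial $g$ with $g(0)=0$, $g(1)=1$ and $0\le g<1$ on the rest of the range of $\beta$. Choose an invariant polynomial $p$ which is nonnegative on $\mathcal N$ and vanishes there only at $\nu_0$. Then take $\alpha=g(\beta)(1-\epsilon p\beta^2)$ with $\epsilon>0$ small.

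By \cite{A1}, applying the multiplier $\alpha^k$ to $f_j$ gives a test function supported in $\log\|x\|\ll k$.

\emph{Step 2: the auxiliary places.} Finitely many $\sigma$ which are unramified outside $S$ have $\nu(\sigma)=\nu_0$. Choose a nonempty finite set $V$ of places outside $S$ such that, for these $\sigma$, the equality $c(\sigma)=c$ on $V$ implies it everywhere outside $S$. Then it also implies $M=G_j$. Let $t_0\in\widehat T^V$ represent $(c_v)_{v\in V}$, with $x_0=\log|t_0|$ dominant.

Let $W_j\subset W^V$ be the set of elements taking the dominant chamber into the dominant chamber of $G_j$. For $h\in\C[Y^V]$ let $f_j[k,h]$ be obtained from $f_j$ by applying $\alpha^k$ and replacing the components at $V$ with $\sum_{w\in W_j}w(h)$. If all exponents of $h$ are strictly dominant, (I1) and (C4) show that these functions are again transfers of each other. So \eqref{eq:geom} holds for them.

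Call $t$ a weight of $\sigma$ if $wt$ is a weight of $I(\sigma_V)$ for some $w\in W_j$. By the geometric lemma, along a family of twists of $\sigma$ each weight moves in a coset
\[
Z=w\big(t_\sigma\,(Z(\widehat M)^0)^V\big),
\]
where $t_\sigma$ is a weight of $\sigma_V$ on $M$, and $w\in W^V$ keeps the positive roots of $M$ positive. The central character of $\sigma$ is unitary, so $\log|t_\sigma|$ is orthogonal to $(\mathfrak a_M^*)^V$.

Suppose $t_0\in Z$. Then $\log|t_\sigma|$ is dominant for $M$, so $\sigma_V$ is spherical by (I2). Moreover the weights $t\in Z$ of unitary twists satisfy $\log|t|=x_0-\mathrm{pr}(x_0)$, where $\mathrm{pr}$ is the orthogonal projection onto $w(\mathfrak a_M^*)^V$. Let $\mathcal X$ be the finite set of vectors $x_0-\mathrm{pr}(x_0)$, for all $M$ and $w$. Note that $\langle x_0-x,x_0\rangle>0$ for $x\in\mathcal X$, $x\ne x_0$.

\emph{Step 3: the Hecke operator.} Choose a strictly dominant $\lambda\in Y^V$ with $\langle x_0-x,\lambda\rangle>0$ for all $x\in\mathcal X$, $x\ne x_0$, and with
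\begin{equation}\label{eq:generic}
\sum_{v\in V}\log q_v\,\langle\rho_P,w_v\lambda_v\rangle\ne0
\end{equation}
for all $w\in W^V$ and all proper standard parabolic subgroups $P$ of the $G_j$. For a basis $(y_i)$ of $Y^V$ put
\[
b(t)=(t/t_0)^\lambda\prod_i\frac{1+(t/t_0)^{y_i}}2.
\]
We replace $\lambda$ by a large multiple. Then $|b(t)|<1$ whenever $\log|t|\in\mathcal X$ and $t\ne t_0$. Step 4 requires a further lower bound on this multiple, depending only on $\alpha$ and $V$.

The weights of unitary representations are bounded. Hence there is $C$ such that $\alpha(\nu(\sigma))|b(t)|\le1/2$ for all weights $t$ of $\sigma$, if $\|\nu(\sigma)\|>C$. The remaining $\sigma$ give finitely many cosets $Z$. Choose $u\in\C[Y^V]$ with $u(t_0)=1$ which vanishes on those cosets that do not contain $t_0$.

On the other cosets $\alpha(\nu(\sigma))|b(t)|\le1$. Equality forces $\nu(\sigma)=\nu_0$ and $t=t_0$, so by Step 2 it forces $\sigma$ to occur in $R_j^0$. By compactness there is $0<\varrho<1$ with
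\begin{equation}\label{eq:gap}
\alpha(\nu(\sigma))\,|b(t)|\le\varrho
\end{equation}
for all $\sigma$ not occurring in $R_j^0$ and all weights $t$ of $\sigma$ with $u(t)\ne0$.

Let $d=|W^V|$, which bounds the dimensions of the spaces of Iwahori invariants. Put $h_k=u^du_kb^k$, where $u_k$ is chosen so that $h_k-1$ vanishes to order $d$ at $t_0$. We can take $u_k$ in a fixed finite dimensional space, with coefficients polynomial in $k$. Write $f_{j,k}=f_j[k,h_k]$.

\emph{Step 4: the geometric side.} For large $k$ the exponents of $h_k$ are $k\lambda+O(k)$, with an implied constant independent of $\lambda$. So they are strictly dominant. Let $\gamma\in G_j(F)$ be conjugate into the support of $f_{j,k}$, modulo $A_\infty$. By (I1) it is $G$-regular.

Suppose $\gamma$ lies in a proper rational parabolic subgroup $P$. The product formula gives $\sum_v\log\delta_{P,v}(\gamma)=0$. The places outside $V$ contribute $O(k)$, again uniformly in $\lambda$. By (I1) and \eqref{eq:generic} the contribution of $V$ is larger than this in absolute value, if the multiple in Step 3 is large enough. This is a contradiction, so $\gamma$ is elliptic.

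By reduction theory the diagonal restriction of the kernel of $f_{j,k}$ is therefore supported in the part $\Omega_k$ of a Siegel set where the logarithmic height is $O(k)$. Its integral over the image of $\Omega_k$ is $J_\el(f_{j,k})$.

\emph{Step 5: the spectral side.} Write the operator defined by $f_{j,k}$ on the full $L^2$-space as $A_k^0+A_k$, where $A_k^0$ is its restriction to $R_j^0$. Let $\mathcal D$ be a high power of $1+\Delta$, where $\Delta$ is the Laplacian at infinity. We claim that $\|\mathcal DA_k\mathcal D\|$ decays exponentially in $k$.

By the spectral decomposition, valid for coverings \cite{MW1}, it suffices to bound the norm uniformly on the $I(\sigma)$. There $\mathcal D$ is bounded by a power of $1+\|\nu(\sigma)\|$, which one factor $\alpha$ absorbs. Each $w(b)$ acts on the Iwahori invariants with uniformly bounded norm. A bounded matrix of size at most $d$ and spectral radius $\rho$ has $k$-th power $O(k^d\rho^{k-d})$, by unitary triangularization. Apply this on the image of $w(u)^d$, and use \eqref{eq:gap}. The claim follows.

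For $x$ in a Siegel set, the number of rational $\gamma$ with $x^{-1}\gamma x$ in a fixed compact set is $O(\delta_B(x))$. Sobolev's inequality thus gives $|\varphi(x)|^2\ll\delta_B(x)\|\mathcal D\varphi\|_2^2$ at a fixed level. So the kernel of $A_k$ at $(x,x)$ is $O(\delta_B(x)\|\mathcal DA_k\mathcal D\|)$. Since $\int_{\Omega_k}\delta_B(x)\,dx\ll k^n$, the contribution of $A_k$ to $J_\el(f_{j,k})$ tends to $0$.

The operators $A_k^0$ act on a fixed finite dimensional space. There $w(h_k)$ converges to the projection onto the generalized weight space of $wt_0$. By (I2), for each summand of $R_j^0$ the dimensions of these local weight spaces add up, over $w\in W_j$, to the order $N_0$ of the stabilizer of $t_0$ in $W^V$. The sets $\Omega_k$ exhaust the Siegel set, so
\[
\lim_{k\to\infty}J_\el^{G_j}(f_{j,k})=N_0\tr R_j^0(f_j).
\]
As $N_0$ is independent of $j$, the proposition follows from \eqref{eq:geom}.
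\end{proof}

\subsection{Proof of Theorem~\ref{thm:global}}
We argue by induction on $n$, first for $\GL_n$ and then for $\Sp_{2n}$. By (C3), the discrete representations of a Levi subgroup of $\wG$ are tensor products of those of its factors. So by induction, and the classification for linear groups, an embedded family has the form $c(\Psi)$ with $\Psi$ not discrete. In particular $c(\Psi)$ is not embedded if $\Psi$ is discrete.

Let $\pi\subset R$. If $c(\pi)$ is embedded, it has a parameter. Otherwise apply Proposition~\ref{prop:limit} with $f$ of positive type and $\tr\pi(f)>0$. Then some $R_j^0$ with $j>0$ is nonzero, and again $c(\pi)$ has a parameter.

Let $\Psi$ be discrete. The $c(\Psi)$-part of $I_\disc^{G_j}$ has no terms from proper Levi subgroups, so it is the trace on the discrete spectrum. Sum Proposition~\ref{prop:limit} over $\nu_0$ and over the families which agree with $c(\Psi)$ almost everywhere. For $\GL_n$ this is the assertion. For $\Sp_{2n}$ combine it with \eqref{eq:recursion} and \eqref{eq:SMF}. Only one $\nu_0$ contributes, so $R_\Psi$ is admissible.\qed

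\section{The local correspondence}\label{sec:local}

\subsection{Statement}
In this section $F$ is any $p$-adic field containing $\mu_{2m}$.

\begin{theorem}\label{thm:LLC}
\begin{enumerate}[leftmargin=*]
\item The map $\tau\mapsto\tilde\tau=\T(\tau)$ is a bijection from the square-integrable representations of $\GL_n(F)$ whose central character is trivial on $\mu_r$, to the genuine square-integrable representations of $\GL_n^{(m)}$.
\item If $\phi$ is relevant and tempered, $\Theta_{\phi,\chi}$ is the character of an irreducible tempered representation $\pi(\phi,\chi)$ of $\Sp_{2n}^{(m)}$. Thus for $\phi=\phi'\oplus\phi''$ and $s$ as in \S~\ref{sec:characters},
\[
(S\Theta_{\phi'}\otimes S\Theta_{\phi''})(f^H)=e(\phi'')\sum_\chi\chi(s)\tr\pi(\phi,\chi)(f).
\]
The representation $\pi(\phi,\chi)$ is square-integrable if and only if $\phi$ is discrete.
\item For any relevant $\phi$, $\Theta_{\phi,\chi}$ is the character of a standard module. Let $\pi(\phi,\chi)$ be its Langlands quotient. Then $(\phi,\chi)\mapsto\pi(\phi,\chi)$ is a bijection onto the irreducible genuine representations of $\Sp_{2n}^{(m)}$.
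\end{enumerate}
\end{theorem}

\subsection{Globalization}
\begin{lemma}\label{lem:glob}
Let $\dot F$ be a totally imaginary number field, and let $U,S'$ be disjoint finite sets of finite places, with $|U|\ge2$.
\begin{enumerate}[leftmargin=*]
\item Given irreducible symplectic parameters $\phi_u$ of dimension $2k$, $u\in U$, there is a cuspidal representation $\Pi$ of $\GL_{2k}$ of symplectic type with these parameters, which is spherical at all other places.
\item Let $\tau_u$, $u\in U$, be square-integrable representations of $\GL_k$, the product of whose central characters is trivial on the roots of unity of $\dot F$. There is a cuspidal $\Pi$, trivial on $A_\infty$ and spherical outside $U$, with $\Pi_u$ an unramified twist of $\tau_u$.
\end{enumerate}
We may require the Satake parameters at $S'$ to have distinct eigenvalues, which in \textup{(1)} also avoid a given finite set.
\end{lemma}
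\begin{proof}
We use the simple trace formula \cite[Theorem~7.1]{A2} for $\SO_{2k+1}$, resp.\ $\GL_k$. For a function which is cuspidal at two places, it equates $I_\disc$ with a finite combination of orbital integrals. At $U$ take pseudo-coefficients, in (1) of members of the packets, and in (2) restricted to $|\det|=1$. At $S'$ take nonzero spherical functions whose Satake transforms vanish on the excluded parameters and are nonnegative on the compact torus; in (2) we use the Weyl discriminant. At the other finite places take units. All these functions are positive at $1$.

Let $\mu_i$ be the exponents of a spherical parameter at one complex place, and put $p=\prod_{i\ne j}(\mu_i-\mu_j)(\mu_i-\mu_j-1)$. At infinity take the spherical function $f_\epsilon$ with transform $p(\nu)h(\epsilon\nu)$. Here $h\neq0$ is an invariant Paley--Wiener function which is nonnegative on the unitary axis. The Plancherel density is a homogeneous polynomial, and the leading part of $p$ has constant sign on that axis. So $f_\epsilon/f_\epsilon(1)$ stays bounded as $\epsilon\to0$, while its support shrinks to the maximal compact subgroup. This totally real subgroup has measure zero in every non-central complex orbit. By dominated convergence only the central terms survive in the limit, and their sum is positive. Hence $I_\disc\ne0$ for small $\epsilon$.

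The factor $p$ kills the terms of $I_\disc$ from proper Levi subgroups, which have a repeated exponent. It also kills the non-generic parameters. This proves (2). In (1) some generic discrete parameter contributes. Its local packets consist of properly induced representations unless they are tempered \cite[\S~1.5]{A4}. So its localization at $u$ is $\phi_u$. As $\phi_u$ is irreducible, the parameter is cuspidal.
\end{proof}

Call a distribution \emph{effective} if it is the character of an admissible direct sum of irreducible representations, possibly of infinite length.

\begin{corollary}\label{cor:eff}
\begin{enumerate}[leftmargin=*]
\item Let $U$ and $I$ be finite sets, and let $U_i\subset U$, $i\in I$, be subsets with $|U_i|\ge2$. For $u\in U_i$ let $\phi_{i,u}$ be an irreducible symplectic parameter over $F$, of dimension $2n_i$. There are unramified parameters $\phi_{i,u}$, $u\notin U_i$, such that
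\[
2^{-|I|}\sum_{s\in\{\pm1\}^I}\ \bigotimes_{u\in U}\T\Big(\bigoplus_{s_i=1}\phi_{i,u},\bigoplus_{s_i=-1}\phi_{i,u}\Big)
\]
is effective.
\item If $\tau$ is as in Theorem~\ref{thm:LLC}\textup{(1)}, then $\T(\tau)\otimes\T(\tau^\vee)$ is effective.
\end{enumerate}
\end{corollary}
\begin{proof}
Take a number field which is dense in $F$ and contains its roots of unity, with an additive character inducing $\psi$ up to a square. Let $\dot F$ be an extension of degree $|U|$ in which the given place splits completely, and identify $U$ with the places above it. Let $S'$ be the set of other finite places at which the data are ramified or Theorem~\ref{thm:transfer}(2) fails.

Using Lemma~\ref{lem:glob}, construct successively distinct $\Pi_i$ such that the Satake parameters of $\Psi=\boxplus\Pi_i$ at $S'$ have distinct eigenvalues (enlarge $S'$ if it is empty). Apply \eqref{eq:main}. At $S'$ and at infinity the local factor is a principal series independent of $s$, by \eqref{eq:induction}. It has a constituent of multiplicity one: at $S'$ because its Jacquet module is multiplicity free, and at infinity because it is spherical. Insert units at the remaining places outside $U$. By linear independence of characters, the distribution in (1) is the character of the multiplicity space of these constituents in $R_\Psi$. The proof of (2) is the same, as $\T$ is compatible with unramified twists.
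\end{proof}

\begin{lemma}\label{lem:L2}
An effective distribution $\Theta$ which is a finite linear combination of the transfers in one of the bases of Lemma~\ref{lem:orth} is a finite sum of square-integrable characters.
\end{lemma}
\begin{proof}
Let $\Theta$ be the character of $\Pi$. Let $P$ be a maximal parabolic subgroup with Levi part $M$, and let $z=z_1^r$, where $z_1$ is in the split center of $M$ and contracts the unipotent radical. Let $K_0$ be a small compact open subgroup with an Iwahori factorization. Casselman's computation of the trace of the double coset $K_0\widehat z^jK_0$ \cite{Cas} shows that the trace of $\widehat z^j$ on $r_P(\Pi)^{K_0\cap M}$ is the mean of $|D^M(y)|^{-1/2}\Theta^\natural(\widehat z^jy)$ over $y\in K_0\cap M$.

By \eqref{eq:character} and (R1) for $H$, $\Theta^\natural(\widehat z^jy)$ tends to $0$ uniformly as $j\to\infty$. So all eigenvalues of $\widehat z$ have absolute value less than $1$, and every summand $\pi$ of $\Pi$ is square-integrable. Its multiplicity is $\Theta(f_\pi)=\langle\Theta,\pi\rangle$. By Bessel's inequality there are finitely many summands.
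\end{proof}

\subsection{Proof of Theorem~\ref{thm:LLC}}
\subsubsection{The general linear group}\label{sec:GL}
By Corollary~\ref{cor:eff}(2), $\T(\tau)$ and $\T(\tau^\vee)$ are scalar multiples of effective distributions. By Lemma~\ref{lem:L2} their tensor product is a sum of square-integrable characters. It has norm $1$, so there is a single term. Thus $\T(\tau)=c\,\tilde\tau$ with $\tilde\tau$ square-integrable and $|c|=1$. By \eqref{eq:near1} and \eqref{eq:character}, $d(\T(\tau))$ is a positive multiple of $d(\tau)$. So $c=1$ by \eqref{eq:d}.

Lemma~\ref{lem:orth} and (R3) now give (1). They also show that no other irreducible tempered representation has nonzero elliptic norm. In particular, by (R3), each $\tilde\tau_1\times\tilde\tau_2$ is irreducible.

\subsubsection{Discrete parameters}
Let $\phi=\oplus_{i\in I}\phi_i$ be discrete. By Lemma~\ref{lem:orth} the $\Theta_{\phi,\chi}$, for all such $\phi$ and all $\chi$, are orthonormal.

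For small elliptic $X$ we have $A(\exp X)=\{\xi\exp(X/r)\}$ with $\xi^2=1$. By \eqref{eq:near1} and \eqref{eq:kappa}, summation over the stable class kills the terms $\xi\ne1$ of \eqref{eq:character}. The term $\xi=1$ occurs only when $n''=0$. Therefore $d(\T_{\phi,s})=0$ for $s\ne1$, and $d(\T_{\phi,1})>0$. Hence
\begin{equation}\label{eq:dpos}
d(\Theta_{\phi,\chi})>0\qquad\text{for all }\chi.
\end{equation}

Apply Corollary~\ref{cor:eff}(1) with $U=\{0\}\sqcup I$, $U_i=\{0,i\}$ and $\phi_{i,0}=\phi_{i,i}=\phi_i$. By \eqref{eq:induction} the factor at the place $i$ is $\Xi_{i,+}+s_i\Xi_{i,-}$, where $\Xi_{i,\pm}$ is induced from a principal series of a general linear group and $\Theta_{\phi_i,\pm}$. The element $\s(-1)$ acts on $\Xi_{i,\pm}$ by $\pm1$. Separating central characters, we find that
\[
\Theta_{\phi,\chi}\otimes\bigotimes_{i\in I}\Xi_{i,\chi_i}
\]
is effective for each $\chi=(\chi_i)$. We treat $|I|=1$ first, where $\Xi_{i,\pm}=\Theta_{\phi,\pm}\ne0$. Once that case is complete, $\Xi_{i,\pm}$ is a nonzero character in general. So $\Theta_{\phi,\chi}$ is a scalar multiple of an effective distribution.

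By Lemma~\ref{lem:L2}, \eqref{eq:d} and \eqref{eq:dpos}, we get $\Theta_{\phi,\chi}=\sum a_\pi\pi$ with $\pi$ square-integrable and $a_\pi>0$. By orthogonality, different $\chi$ involve different $\pi$. Now apply Corollary~\ref{cor:eff}(1) with two places and the parameter $\phi$ at both. It shows that $\sum_\chi\Theta_{\phi,\chi}\otimes\Theta_{\phi,\chi}$ is effective, so $a_\pi^2\in\Z$. Since $\sum a_\pi^2=1$, $\Theta_{\phi,\chi}$ is irreducible.

\subsubsection{Positivity and exhaustion}\label{sec:exh}
Suppose $\phi=\oplus_{i\in I}\phi_i$ with $\phi_i$ irreducible symplectic, repetitions allowed. Choose a discrete $\rho=\oplus_{i\in I}\rho_i$ with $\dim\rho_i=\dim\phi_i$. By Corollary~\ref{cor:eff}(1), $\sum_\chi\Theta_{\phi,\chi}\otimes\pi(\rho,\chi)$ is effective, where $\chi$ is pulled back along the surjection $\cS_\rho\to\cS_\phi$. So each $\Theta_{\phi,\chi}$ is effective. By \eqref{eq:induction} this extends to all relevant tempered $\phi$.

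Write such a parameter as $\phi=\phi_0\oplus\bigoplus_{j=1}^l(\tau_j\oplus\tau_j^\vee)$, with $\phi_0$ discrete and $\tau_j$ irreducible. Let $\mathcal J$ be the set of distinct symplectic $\tau_j$ not contained in $\phi_0$. Then $\cS_\phi=\cS_{\phi_0}\times\{\pm1\}^{\mathcal J}$. For a character $\chi_0$ of $\cS_{\phi_0}$, \eqref{eq:induction} gives
\begin{equation}\label{eq:sum}
\sum_{\chi|_{\cS_{\phi_0}}=\chi_0}\Theta_{\phi,\chi}=\tilde\tau_1\times\cdots\times\tilde\tau_l\rtimes\pi(\phi_0,\chi_0).
\end{equation}
Thus every $\T_{\phi,s}$ is a combination of summands of the representations \eqref{eq:sum}.

By Lemma~\ref{lem:orth}, a square-integrable $\pi$ pairs nontrivially with some $\T(\phi',\phi'')$. By (R3) this forces $l=0$ for $\phi=\phi'\oplus\phi''$, and $\pi=\pi(\phi,\chi)$ for some $\chi$. So the discrete pairs $(\phi,\chi)$ classify the square-integrable representations. It follows that the conjugacy classes of inducing data in (R2) correspond bijectively to the pairs $(\phi,\chi_0)$ in \eqref{eq:sum}.

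Suppose that $\tilde\tau\rtimes\pi(\phi_0,\chi_0)$ is reducible. By (R3) a summand pairs nontrivially with some $\T(\phi',\phi'')$, where $\phi',\phi''$ are discrete. Necessarily $\phi'\oplus\phi''=\phi_0\oplus\tau\oplus\tau^\vee$. Hence $\tau$ is symplectic and not contained in $\phi_0$.

\subsubsection{Irreducibility}
By \S~\ref{sec:GL}, \S~\ref{sec:exh} and (R2), the endomorphism algebra of \eqref{eq:sum} has dimension at most $2^{|\mathcal J|}$. The left side has $2^{|\mathcal J|}$ effective terms. If they are all nonzero, they are therefore irreducible and distinct. We show that they are linearly independent.

For $J\subset\mathcal J$ let $s_J\in\{\pm1\}^{\mathcal J}$ be $-1$ exactly on $J$. Put $E_J=\sum_\chi\chi(s_J)\Theta_{\phi,\chi}$, summed as in \eqref{eq:sum}, and $\tau_J=\oplus_{\tau\in J}\tau$. By \eqref{eq:induction}, $E_J$ is induced from $\sigma_J\otimes E_J^0$ on a Levi subgroup $M_J$. Here $\sigma_J$ is obtained from $\otimes_j\tilde\tau_j$ by omitting one copy of each $\tau\in J$, and
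\[
E_J^0=|\cS_{\phi_0}|^{-1}\sum_{s\in\cS_{\phi_0}}\chi_0(s)\,\T(\phi_0^{s=1}\oplus\tau_J,\ \phi_0^{s=-1}\oplus\tau_J).
\]
By Lemma~\ref{lem:orth}, $E_J^0$ is nonzero on the elliptic set.

In a nontrivial relation among the $E_J$, choose $J$ occurring with $|J|$ maximal, and restrict to the elliptic elements of $M_J$. Only those $E_{J'}$ with $M_{J'}$ conjugate to $M_J$ survive. Their normalized restrictions are $\sum_ww(\sigma_{J'})\otimes E_{J'}^0$, summed over the Weyl group of $M_J$. The Weyl orbits of the $\sigma_{J'}$ are distinct, and square-integrable characters are linearly independent on the elliptic set. This is a contradiction.

Part (2) follows. By (R2) every irreducible tempered representation is obtained exactly once. Part (3) now follows from \eqref{eq:induction}, (R4), and the irreducibility of tempered induction for $\GL_k^{(m)}$, which holds by \S~\ref{sec:GL} and (R2).\qed

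\section{The multiplicity formula}

Over $\C$ we have $\cS_\phi=1$. For relevant $\phi$, $\Theta_{\phi,1}$ is a principal series by \eqref{eq:induction}, and we let $\pi(\phi,1)$ be its Langlands constituent. The next lemma makes the Ramanujan conjecture unnecessary for our purposes.

\begin{lemma}\label{lem:irr}
If a relevant parameter $\phi$ corresponds to a unitary generic representation of $\GL_{2n}(F)$, then $\Theta_{\phi,\chi}$ is irreducible.
\end{lemma}
\begin{proof}
Over $\C$ the exponents of $\phi$ are less than $1/2$ in absolute value. So the inducing character has exponent less than $1$ on each coroot, and the principal series is irreducible by Zhelobenko's criterion.

Let $F$ be $p$-adic. Let $\lambda_\phi$ be the infinitesimal parameter of $\phi$, i.e., the underlying semisimple representation of the Weil group. We first show that it depends only on the cuspidal support of $\pi(\phi,\chi)$. For $\SO_{2n+1}$ this is known \cite{Mou}.

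Let $\sigma$ be a supercuspidal constituent of $r_P(\pi(\phi,\chi))$. It then occurs in the Jacquet module of the true character $\T(\phi,0)=\sum_\chi\Theta_{\phi,\chi}$. By (R1), \eqref{eq:character} and Lemma~\ref{lem:Levi}, $r_P(S\Theta_\phi)$ is stable and its transfer is $r_P(\T(\phi,0))$. Indeed this holds on contracting elements, hence everywhere by central translation. Now $r_P(S\Theta_\phi)$ is a combination of stable standard characters whose parameters $\phi_M$ have infinitesimal parameter $\lambda_\phi$. Their transfers are sums of standard modules with the parameters $\phi_M$. A supercuspidal representation occurs in no standard module other than itself. So the parameter of $\sigma$ is one of the $\phi_M$, as required.

Suppose that $\pi(\phi_1,\chi_1)$ is a constituent of $\Theta_{\phi,\chi}$ other than the Langlands quotient. Then $\lambda_{\phi_1}=\lambda_\phi$, and by (R4) the exponent of $\phi_1$ has smaller norm than that of $\phi$. On $\GL_{2n}$ however, the generic representation attached to $\phi$ occurs in every standard module with the same cuspidal support, in particular in that of $\phi_1$. This gives the opposite inequality, a contradiction.
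\end{proof}

Let $F$ be a number field, and let $\Psi=\boxplus_{i=1}^l\Pi_i$ be generic and discrete, with local parameters $\phi_v=\oplus_i\phi_{i,v}$. The group $\cS_\Psi=\{\pm1\}^l$ maps to each $\cS_{\phi_v}$. If all $\phi_v$ are relevant, let $e_\Psi$ be the character of $\cS_\Psi$ with $e_\Psi(s_i)=\prod_ve(\phi_{i,v})$. For unramified $\phi_v$, both $\cS_{\phi_v}$ and the signs $e(\phi_{i,v})$ are trivial.

\begin{theorem}\label{thm:mult}
If some $\phi_v$ is not relevant then $R_\Psi=0$. Otherwise
\[
R_\Psi\cong\bigoplus_{(\chi_v):\ \prod_v\chi_v|_{\cS_\Psi}=e_\Psi}\ \bigotimes_v\pi(\phi_v,\chi_v).
\]
In particular $R_\Psi$ is multiplicity free, and its summands have the parameter $\phi_v$ at every place. It is nonzero if and only if all $\phi_v$ are relevant and $e_\Psi$ is trivial on the kernel of $\cS_\Psi\to\prod_v\cS_{\phi_v}$.
\end{theorem}
\begin{proof}
The signs $\varepsilon$ in \eqref{eq:main} equal $1$. If some $\phi_v$ is not relevant, all terms vanish by \S~\ref{sec:characters}. Otherwise
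\[
\tr R_\Psi=2^{-l}\sum_{s\in\cS_\Psi}e_\Psi(s)\bigotimes_v\sum_{\chi_v}\chi_v(s)\Theta_{\phi_v,\chi_v}.
\]
By Theorem~\ref{thm:LLC} and Lemma~\ref{lem:irr}, the $\Theta_{\phi_v,\chi_v}$ are the characters of the distinct irreducible representations $\pi(\phi_v,\chi_v)$. Summing over $s$ completes the proof.
\end{proof}

\begin{thebibliography}{AGIKMS}
\bibitem[A1]{A1} J. Arthur, \emph{A Paley--Wiener theorem for real reductive groups}, Acta Math. 150 (1983).
\bibitem[A2]{A2} J. Arthur, \emph{The invariant trace formula II. Global theory}, J. Amer. Math. Soc. 1 (1988).
\bibitem[A3]{A3} J. Arthur, \emph{On elliptic tempered characters}, Acta Math. 171 (1993).
\bibitem[A4]{A4} J. Arthur, \emph{The endoscopic classification of representations}, AMS Colloq. Publ. 61, 2013.
\bibitem[AC]{AC} J. Arthur and L. Clozel, \emph{Simple algebras, base change, and the advanced theory of the trace formula}, Ann. of Math. Stud. 120, 1989.
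\bibitem[AGIKMS]{AGIKMS} H. Atobe, W. T. Gan, A. Ichino, T. Kaletha, A. M\'inguez and S. W. Shin, \emph{Local intertwining relations and co-tempered $A$-parameters of classical groups}, arXiv preprint, 2024.
\bibitem[BJ]{BJ} D. Ban and C. Jantzen, \emph{The Langlands quotient theorem for finite central extensions of $p$-adic groups}, Glas. Mat. 48 (2013).
\bibitem[BLS]{BLS} W. Banks, J. Levy and M. Sepanski, \emph{Block-compatible metaplectic cocycles}, J. Reine Angew. Math. 507 (1999).
\bibitem[Cas]{Cas} W. Casselman, \emph{Characters and Jacquet modules}, Math. Ann. 230 (1977).
\bibitem[CD]{CD} L. Clozel and P. Delorme, \emph{Le th\'eor\`eme de Paley--Wiener invariant pour les groupes de Lie r\'eductifs}, Invent. Math. 77 (1984).
\bibitem[CHL]{CHL} R. Cluckers, T. Hales and F. Loeser, \emph{Transfer principle for the fundamental lemma}, in: On the stabilization of the trace formula, Int. Press, 2011.
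\bibitem[F1]{F1} Y. Flicker, \emph{Automorphic forms on covering groups of $\GL(2)$}, Invent. Math. 57 (1980).
\bibitem[F2]{F2} Y. Flicker, \emph{Regular trace formula and base change for $\GL(n)$}, Ann. Inst. Fourier 40 (1990).
\bibitem[FK]{FK} Y. Flicker and D. Kazhdan, \emph{Metaplectic correspondence}, Publ. Math. IH\'ES 64 (1986).
\bibitem[GG]{GG} W. T. Gan and F. Gao, \emph{The Langlands--Weissman program for Brylinski--Deligne extensions}, Ast\'erisque 398 (2018).
\bibitem[GI]{GI} W. T. Gan and A. Ichino, \emph{The Shimura--Waldspurger correspondence for $\mathrm{Mp}_{2n}$}, Ann. of Math. 188 (2018).
\bibitem[GS]{GS} W. T. Gan and G. Savin, \emph{Representations of metaplectic groups I}, Compos. Math. 148 (2012).
\bibitem[HD]{HD} C. Halleck-Dub\'e, \emph{The weighted fundamental lemma for non-split groups}, arXiv:2611.26750.
\bibitem[HL]{HL} X. He and G. Lusztig, \emph{A generalization of Steinberg's cross section}, J. Amer. Math. Soc. 25 (2012).
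\bibitem[Kap]{Kap} E. Kaplan, \emph{Doubling constructions: the complete $L$-function for coverings of the symplectic group}, arXiv preprint, 2020.
\bibitem[Kat]{Kat} S. Kato, \emph{Irreducibility of principal series representations for Hecke algebras of affine type}, J. Fac. Sci. Univ. Tokyo 28 (1981).
\bibitem[KP]{KP} D. Kazhdan and S. Patterson, \emph{Metaplectic forms}, Publ. Math. IH\'ES 59 (1984).
\bibitem[Ko1]{Ko1} R. Kottwitz, \emph{Stable trace formula: elliptic singular terms}, Math. Ann. 275 (1986).
\bibitem[Ko2]{Ko2} R. Kottwitz, \emph{Transfer factors for Lie algebras}, Represent. Theory 3 (1999).
\bibitem[LS1]{LS1} R. Langlands and D. Shelstad, \emph{On the definition of transfer factors}, Math. Ann. 278 (1987).
\bibitem[LS2]{LS2} R. Langlands and D. Shelstad, \emph{Descent for transfer factors}, in: The Grothendieck Festschrift II, 1990.
\bibitem[LZ]{LZ} N. H. Le and Y. Zhao, \emph{Depth-0 supercuspidal $L$-packets of tame covers}, arXiv:2611.17399.
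\bibitem[L1]{L1} W.-W. Li, \emph{Transfert d'int\'egrales orbitales pour le groupe m\'etaplectique}, Compos. Math. 147 (2011).
\bibitem[L2]{L2} W.-W. Li, \emph{La formule des traces pour les rev\^etements de groupes r\'eductifs connexes II}, Ann. Sci. \'Ec. Norm. Sup\'er. 45 (2012); \emph{IV}, Ann. Inst. Fourier 64 (2014). Section numbers refer to part II.
\bibitem[L3]{L3} W.-W. Li, \emph{Stable conjugacy and epipelagic $L$-packets for Brylinski--Deligne covers of $\Sp(2n)$}, arXiv:1703.04365.
\bibitem[L4]{L4} W.-W. Li, \emph{Stabilization of the trace formula for metaplectic groups}, arXiv:2109.06581; \emph{Arthur packets for metaplectic groups}, arXiv:2410.13606.
\bibitem[Lu1]{Lu1} C. Luo, \emph{Knapp--Stein dimension theorem for finite central covering groups}, Pacific J. Math. 306 (2020).
\bibitem[Lu2]{Lu2} C. Luo, \emph{Endoscopic character identities for metaplectic groups}, J. Reine Angew. Math. 768 (2020).
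\bibitem[Mc]{Mc} P. McNamara, \emph{Principal series representations of metaplectic groups over local fields}, in: Multiple Dirichlet series, $L$-functions and automorphic forms, Birkh\"auser, 2012.
\bibitem[MW1]{MW1} C. M\oe glin and J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge, 1995.
\bibitem[MW2]{MW2} C. M\oe glin and J.-L. Waldspurger, \emph{Stabilisation de la formule des traces tordue}, Birkh\"auser, 2016.
\bibitem[Mou]{Mou} A. Moussaoui, \emph{Centre de Bernstein dual pour les groupes classiques}, Represent. Theory 21 (2017).
\bibitem[N]{N} B. C. Ng\^o, \emph{Le lemme fondamental pour les alg\`ebres de Lie}, Publ. Math. IH\'ES 111 (2010).
\bibitem[R]{R} J. Rogawski, \emph{An application of the building to orbital integrals}, Compos. Math. 42 (1981).
\bibitem[Sa]{Sa} G. Savin, \emph{On unramified representations of covering groups}, J. Reine Angew. Math. 566 (2004).
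\bibitem[St]{St} R. Steinberg, \emph{Regular elements of semisimple algebraic groups}, Publ. Math. IH\'ES 25 (1965).
\bibitem[W1]{W1} J.-L. Waldspurger, \emph{Le lemme fondamental implique le transfert}, Compos. Math. 105 (1997); \emph{Endoscopie et changement de caract\'eristique}, J. Inst. Math. Jussieu 5 (2006).
\bibitem[W2]{W2} J.-L. Waldspurger, \emph{L'endoscopie tordue n'est pas si tordue}, Mem. Amer. Math. Soc. 194 (2008).
\bibitem[We]{We} M. Weissman, \emph{$L$-groups and parameters for covering groups}, Ast\'erisque 398 (2018).
\end{thebibliography}
\end{document}
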